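# Diffusing orbits in a disordered nonlinear Schrödinger lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cubic Schrödinger equation on $\mathbb Z$ with a random potential and small random hopping coefficients whose law allows arbitrarily weak links. The linear equation is dynamically localized. We prove that the nonlinear one is not: almost surely there is a solution, supported initially on four sites, for which every positive moment of the position is unbounded in time. Along a sequence of times, a mass $(\log t)^{-o(1)}$ is found at a distance of order $\log t$. The four sites shadow an infinite chain of homoclinic orbits and act as a controller for the rest of the lattice. The main tool is a balancing theorem, which selects the chain so that infinitely many elliptic modes remain under control for all time.

**Keywords:** shadowing, homoclinic chain, Arnold diffusion, nonlinear Anderson model

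**MSC:** 37K60, 37J40, 37C50, 82B44

## 1 Introduction and main result

This paper is about *diffusing orbits* in an infinite complex lattice: solutions that carry mass from a bounded region to arbitrarily distant sites. Bourgain's question [Bo] on the growth of Sobolev norms for the cubic Schrödinger equation on $\mathbb T^2$ asks for such orbits in the lattice of Fourier modes. Finite transfers were obtained in [CK, GK] by shadowing a heteroclinic chain, and Chen [Ch] has recently constructed solutions whose norms tend to infinity.

Delshams, Simon and Zgliczyński [DSZ, DZ] isolated the geometry behind the finite transfers, with the aim of finding diffusing orbits in other systems. The theorem of [DZ] concerns finite chains. It requires heteroclinic connections between consecutive sites, and invariant coordinate hyperplanes, which keep the modes away from the chain at rest. Infinite chains are followed in the pendulum lattices of [KLS, GG], with couplings designed for that purpose.

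We treat a lattice that has none of this structure and whose linear dynamics forbids transport: the nonlinear Schrödinger chain with disorder. Whether nonlinearity can destroy Anderson localization is a long-standing question; see the survey [FKS]. Simulations show spreading [PS, FlKS], and Basko [Ba] attributes it to Arnold diffusion; see also [Au]. The theorems known to us point the other way. They construct localized solutions [FSW, BW], or show that spreading is very slow if it occurs [WZ, DHP, DGHH]. We know of no earlier proof that a localized initial state spreads in such a chain.

### 1.1 The lattice

We consider
$$
i\dot q_x=(Hq)_x+|q_x|^2q_x,\qquad (Hq)_x=v_xq_x+J_xq_{x+1}+J_{x-1}q_{x-1},\qquad x\in\mathbb Z, \tag{1.1}
$$
with $J_x=\varepsilon\xi_x$. The flow is global in $\ell^2$ and conserves mass and energy. We make three hypotheses.

- **H1:** The $v_x$ are i.i.d., with a bounded density supported in $[-\frac12,\frac12]$.
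- **H2:** The $\xi_x\in(0,1]$ are i.i.d. and independent of $v$, and $\mathbb E\log(1/\xi_0)<\infty$.
- **H3:** There are *weak links*: $\mathbb P(\xi_0<r)>0$ for every $r>0$.

For small $\varepsilon$, almost surely, every finitely supported solution of the linear equation $i\dot q=Hq$ has bounded moments $\mathcal M_p(t)=\sum_x|x|^p|q_x(t)|^2$.

**Theorem 1.** *Under Hypotheses **H1–H3** there is $\varepsilon_0>0$ such that, for $0<\varepsilon<\varepsilon_0$, the following holds almost surely. There are a solution of (1.1) with $q(0)$ supported on four consecutive sites, a constant $c>0$ and times $t_k\to\infty$ such that*
$$
\sum_{|x|\ge c\log t_k}|q_x(t_k)|^2\ \ge\ (\log t_k)^{-o(1)} .
$$
*In particular $\mathcal M_p(t_k)\ge(\log t_k)^{p-o(1)}$, and so $\sup_{t\ge0}\mathcal M_p(t)=\infty$, for every $p>0$.*

**Remark 2.** Rescaling $q$ gives any positive coefficient in front of the nonlinearity. The change $q_x\mapsto(-1)^x\bar q_x$ gives the negative ones. The hopping may equal $\varepsilon$ except on a set of bonds of arbitrarily small density.

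**Remark 3.** Exactly constant hopping is not covered. The initial datum is specially chosen, and its mass is not small. The growth occurs along a sequence of times, between which the solution returns to an exponentially localized state. Nothing is claimed about typical data.

### 1.2 The mechanism

Somewhere in the lattice there are four sites, the *core*, joined to the rest by two very weak links. The core has transversal homoclinic orbits. Each excursion along one of them sends a *pulse* into one of the two half-lines, and shadowing lets us choose its time and phase approximately. We use the pulses to grow a standing wave at a distant site, remove it, and start again farther away.

The difficulty is that pulses cannot be made small. Growing the wave takes exponentially many of them, and each one also excites the nearby modes, which interact nonlinearly. Two facts resolve this. First, in one dimension a source at any site is equivalent to a signal entering through the end of the half-line. Hence the nonlinear terms become a small disturbance of the pulse train. Second, the pulses can be chosen so that the disturbed train never accumulates at any of a prescribed infinite list of frequencies.

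Steering slow variables by symbolic dynamics is a standard idea in Arnold diffusion; see [GT]. Our filters are modelled on noise shaping in one-bit quantization [DD]. The greedy step in the balancing theorem is in the spirit of Blackwell [Bl].

The paper is organized as follows. Section 2 collects the properties of the linear chain. Section 3 constructs the core and its shadowing orbits. Section 4 proves the balancing theorem. Section 5 studies the dynamics close to a distant standing wave. Theorem 1 is proved in Section 6, and one probabilistic lemma is left to the Appendix.

Throughout, $\eta>0$ is a small numerical constant, fixed in Section 5. The number $\varepsilon_0$ is small in terms of $\eta$ and the two laws, and $\rho=\varepsilon^{1-\eta}$. We write $\hat f(E)=\int e^{iEt}f(t)\,dt$, and $\hat\alpha(E)=\sum_n e^{iEn}\alpha_n$ for sequences. We put $\langle t\rangle=1+|t|$. The symbol $[\zeta]_r$ denotes the point of the disc $\{|\cdot|\le r\}\subset\mathbb C$ closest to $\zeta$.

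## 2 The linear chain

Let $H_\infty$ be the restriction of $H$ to $x\ge1$, and $H_n$ its restriction to $[1,n]$. Put
$$Q_n(x,y)=\sup_{|f|\le1}|\langle\delta_x,f(H_n)\delta_y\rangle|.$$
The fractional moment method ([AM], [Ai], [AW, Chapters 6–7]) gives the following bound. For $0<s<1$, small $\varepsilon$ and any fixed hopping coefficients in $(0,\varepsilon]$,
$$\mathbb E\,Q_n(x,y)\le C_s(C_s\varepsilon^s)^{|x-y|},\qquad n\le\infty,$$
where $C_s$ depends only on $s$ and the law of $v_0$.

For $s=1-\eta/2$ the right side is at most $C_s(\rho/2)^{|x-y|}$. Sum these bounds with weights $n^{-2}\rho^{-|x-y|}$ over dyadic $n$, or $y^{-2}\rho^{-|x-y|}$ for $n=\infty$. Together with the law of large numbers for $\log\xi_x$, this gives almost surely a finite $K$ with
$$
Q_n(x,y)\le Kn^2\rho^{|x-y|}\ \ (n\text{ dyadic}),\qquad Q_\infty(x,y)\le Ky^2\rho^{|x-y|},\qquad \prod_{y<x}J_y^{-1}\le K\varepsilon^{-(1+\eta)x}. \tag{2.1}
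$$

Let $p_x$ be the polynomial of degree $x-1$ with $p_x(H_\infty)\delta_1=\delta_x$. Its three-term recursion gives
$$
|p_x(E)|\le 12^x\prod_{y<x}J_y^{-1}\le K\varepsilon^{-(1+2\eta)x},\qquad E\in\mathbb C,\ |E|\le10. \tag{2.2}
$$

**Lemma 4.** *For dyadic $n\le R$, with $C=C(K,\varepsilon)$,*
$$
|((e^{-itH_R}-e^{-itH_n})\delta_1)_x|\le C|t|\,\varepsilon^{(1-2\eta)\max(x,n)},\qquad |(e^{-itH_R}\delta_1)_x|\le C\langle t\rangle\varepsilon^{(1-2\eta)x}.
$$

**Proof.** By Duhamel's formula at the bond $(l,l+1)$ and (2.1), the difference between the boxes $2l$ and $l$ is at most $C|t|\,l^4\rho^{\max(x,l)}$. It vanishes for $x>2l$. Sum over dyadic $l\ge n$. The case $n=1$ gives the second bound. ∎

We write $\lambda_1>\lambda_2>\cdots$ for the eigenvalues of $H_R$.

**Lemma 5.** *With positive probability there are infinitely many dyadic $R$, called* targets, *with the following properties. First, $\lambda_1-\lambda_2\ge d_R$, where $d_R\to0$ and $d_R=R^{-o(1)}$. Second, the normalized top eigenvector $\psi$ has its largest entry at a site $x_*\in[R/32,R/16]$.*

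The proof is in the Appendix. Since $|\psi_x\psi_{x_*}|\le Q_R(x,x_*)$, we have $|\psi_x|\le KR^{5/2}\rho^{|x-x_*|}$.

## 3 The core and its homoclinic orbits

Call the amplitudes at the four sites of the core $a_-,b_-,b_+,a_+$, from left to right. Call those on the two half-lines $q^\pm_x$, $x\ge1$, numbered away from the core. The link between $a_\pm$ and $q_1^\pm$ is $\kappa_\pm$.

Fix $v_*$ in the support of $v_0$ and $J_*>0$ in the support of $J_0$. The *nominal* core has potential $v_*$ at each site, links $J_*$ between $a_\pm$ and $b_\pm$, and a link $\kappa_0$ between $b_-$ and $b_+$.

### 3.1 One dimer

For $\kappa_0=0$ the isolated core consists of two copies of
$$
i\dot a=(v_*+|a|^2)a+J_*b,\qquad i\dot b=(v_*+|b|^2)b+J_*a .
$$
For $B>0$ put $\omega=v_*+2J_*+B^2$ and $\mu=2B\sqrt{J_*}$. Substitution shows that
$$
a^0,\ b^0=e^{-i\omega t}\left(\sqrt{J_*}\mp B\operatorname{sech}\mu t-iB\tanh\mu t\right)
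$$
is a solution. Modulo the phase, it is homoclinic to the standing wave $a=b$ of frequency $\omega$, which is a saddle with exponents $\pm\mu$. For $\nu=E-\omega\ne0$,
$$
\hat a^0(E),\ \hat b^0(E)=\frac{\pi B}{\mu}\left(\frac1{\sinh(\pi\nu/2\mu)}\mp\frac1{\cosh(\pi\nu/2\mu)}\right)\ne0 . \tag{3.1}
$$
For large $\omega$, along these solutions $-\frac d{dt}\arg a=\omega+O(\sqrt\omega)$.

### 3.2 Two dimers

Give the two dimers the frequencies $\omega_-=\Omega$ and $\omega_+=5\Omega$, with $\Omega$ large. Let $\mathbf c\in\mathbb R^2$ be the deviation of the mass and energy of the core from the corresponding values.

Near the orbits above, the relative phase of $a_-$ and $a_+$ is monotone. The section on which it vanishes has coordinates $Z=(b_-/a_-,b_+/a_+)$, $\mathbf c$, and the common phase $\theta$. Indeed, at fixed $Z$ the total mass and energy determine the two masses, because $\omega_-\ne\omega_+$.

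Let $F$ be the return map, in the variable $Z$, of the isolated nominal core at $\mathbf c=0$. For small $\kappa_0$ it has a hyperbolic fixed point near $(1,1)$. Call the corresponding solution $\mathcal O$. Its frequencies lie in $\omega'+\nu'\mathbb Z$, with $\omega'\approx\Omega$ and $\nu'\approx4\Omega$. So none lies in $[-4,4]$.

We use Melnikov's theorem in the following form [Pa1]; see also [HM]. Suppose that the stable and unstable tangent spaces along a homoclinic orbit of a hyperbolic equilibrium meet in one dimension. Then a small periodic perturbation whose Melnikov function has a simple zero has a transversal homoclinic orbit near the unperturbed one.

Take the relative phase as time, and consider the orbit on which only the left dimer makes its loop. Let $\mathcal I$ be the energy of that dimer minus the energy of the standing wave of equal mass. For $\kappa_0=0$ it is a first integral, and $d\mathcal I$ vanishes at the saddle. To first order in $\kappa_0$,
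$$\dot{\mathcal I}=2\kappa_0\operatorname{Im}\left(b_+\,\overline{(i\partial_t-\omega_-)b_-}\right).$$
Here $b_+$ is a multiple of $e^{i\phi-i\omega_+t}$, where $\phi$ is the initial phase. So the Melnikov function is a sinusoid in $\phi$, with amplitude proportional to $|\hat b^0_-(\omega_+)|$. This is nonzero by (3.1). The right dimer is treated in the same way.

We obtain transversal homoclinic orbits $\mathcal O_-$ and $\mathcal O_+$. As $\kappa_0\to0$ they converge locally uniformly to the unperturbed ones. In both time directions they approach time and phase translates of $\mathcal O$, at an exponential rate uniform in $\kappa_0$.

### 3.3 The signal sent to the half-lines

Fix a function $\chi$ of Gevrey class 2 that equals $1$ on $[-2.5,2.5]$, is supported in $[-3.8,3.8]$, and satisfies $\sum_k\chi(E+2\pi k)=1$. Its inverse transform satisfies $\check\chi(n)=\delta_{n0}$ at the integers.

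On each side, omitting the sign $\pm$, define kernels by
$$
\hat\gamma=\chi\,\hat a^0,\qquad \hat g_x=\chi\,p_x/\hat a^0 .
$$
By (3.1), $\hat a^0$ is analytic and nonzero near the support of $\chi$. Hence, by (2.2),
$$
|\gamma(t)|\le Ce^{-c\sqrt{|t|}},\qquad |g_x(t)|\le C\varepsilon^{-(1+2\eta)x}e^{-c\sqrt{|t|}}. \tag{3.2}
$$

It is convenient to work with a *modified system*. Fix a small $r$ and a smooth cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

- In the equations of the core, multiply $\kappa_\pm q_1^\pm$ by the cutoff of $|\mathbf c|/r$.
- In those of the half-lines, multiply $\kappa_\pm a_\pm$ by the cutoff of $\|q^\pm\|_2/r$.

A solution with $\mathbf c(0)=0$ and $q^\pm(0)=0$ then satisfies $|\mathbf c|,\|q^\pm\|_2\le r$ for all time. As long as $\|q^\pm\|_2\le r/4$ it solves (1.1), because conservation of mass and energy gives $|\mathbf c|\le C(r^2+r\max\kappa_\pm)<r/2$.

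Let $X(t)$ be a function to be chosen in Section 6, with $X(t)=0$ for $t<0$. Extend $a_\pm$ to $t<0$ by the solution $\mathcal O$. On each side define
$$
f_x(t)=\delta_{x1}a(t)+\kappa^{-1}1_{x\le X(t)}\left[|q_x|^2q_x\right]_{\kappa^2\varepsilon^{3x/2}},\qquad y_n=\sum_x\int g_x(n-t)f_x(t)\,dt\quad(n\ge0). \tag{3.3}
$$
Lemma 11 will show that the sequence $y$ acts on the half-line as the core and the nearby nonlinear terms do together.

### 3.4 Shadowing

**Definition.** Fix an integer $P$. *Frame* $m\ge0$ is the interval $[mP,(m+1)P)$. A *move* in it is either a *rest* or a *pulse* $(n,\pm,k)$, where $n$ is an integer in the frame and $k\in\{0,1,2,3\}$. Frame $0$, and each frame following a pulse, is *blocked*. The other frames are *free*. We consider only sequences of moves $\mathbf s$ that rest in blocked frames.

A *signal* is a complex sequence $e=(e_n^\pm)$ vanishing for $n<0$. We write $|e|_m$ for its $\ell^1$ norm and $\|e\|_m$ for its maximum norm, over frame $m$ and both sides.

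**Proposition 6.** *One can choose $\Omega$, $\kappa_0$, $P$ and $r$, in this order and with $\kappa_0$ in the support of $J_0$, so that the following holds. Assume that the parameters of the core are within $r$ of the nominal ones, that both half-lines satisfy (2.1), and that $\kappa_\pm$ are small enough. Then each $\mathbf s$ determines a solution of the modified system, with $\mathbf c(0)=0$ and $q^\pm(0)=0$, having these properties.*

*(i) $|y-u|_m\le1/400$ for all $m$. Here $u$ vanishes except at the entries $(n,\pm)$ of the pulses, where it is a unimodular number determined by the moves up to that frame. For given earlier moves and given $(n,\pm)$, its four possible values lie within $1/10$ of the four vertices of a square inscribed in the unit circle.*

*(ii) If $\mathbf s$ and $\mathbf s'$ agree before frame $m$, the two solutions differ by at most $Ce^{-c(mP-t)}$ for $t\le mP$. Moreover $|y_n-y_n'|\le Ce^{-c\sqrt{mP-n}}$ for $n\le mP$.*

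*The constants do not depend on $\kappa_\pm$ or $X$.*

**Proof.** *Pseudo-orbits.* The fixed point and the two homoclinic orbits form a hyperbolic set of $F$. Consider pseudo-orbits $(Z_l^0)_{l\ge0}$ that stay at the fixed point, except for inserted central pieces of $\mathcal O_\pm$, each lasting a time $P/2$. Their jumps are $O(e^{-cP})$. For large $P$, the linearization of $F$ along them has an exponential dichotomy with uniform constants [Pa2].

*Shadowing.* Put $Y=(\mathbf c,\theta,t,q^-,q^+)$, with the norm $C_*|\mathbf c|+|\theta|+|t|+\|q^-\|_2+\|q^+\|_2$. Write the return map of the modified system as
$$(Z,Y)\mapsto(F(Z)+F_1(Z,Y),\,F_2(Z,Y)).$$
For the isolated core, $\mathbf c$ is conserved and the increments of $\theta$ and $t$ depend only on $(Z,\mathbf c)$. The linear flow on the half-lines is an isometry with a bounded generator. Given $\iota>0$, take $C_*$ large and then $r$ and $\kappa_\pm/r$ small. We obtain
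$$
|F_1|\le Cr,\qquad \operatorname{Lip}F_1\le\iota,\qquad \operatorname{Lip}_YF_2\le1+\iota,\qquad \operatorname{Lip}_ZF_2\le C .
$$

A sequence $(Z_l)$ determines $(Y_l)$ by $Y_0=0$ and $Y_{l+1}=F_2(Z_l,Y_l)$. Two such sequences satisfy
$$|Y_l-Y_l'|\le C\sum_{l'<l}(1+\iota)^{l-l'}|Z_{l'}-Z'_{l'}|.$$
Invert the linear part of the equation for $Z-Z^0$ by the dichotomy, with $Z_0-Z_0^0$ in the unstable space of the fixed point. The resulting map preserves the ball $\sup_l|Z_l-Z_l^0|\le C(e^{-cP}+r)$. It is a contraction for the norm $\sup_l\Lambda^{-l}|\cdot|$, where $\Lambda>1$ is below the rate of the dichotomy and $\iota$ is small in terms of $\Lambda$. Its fixed point is the shadowing orbit.

Suppose two pseudo-orbits agree up to the index $L$. The same estimate on $[0,L]$, where the unstable component at $L$ is bounded, gives $|Z_l-Z_l'|+|Y_l-Y_l'|\le C\Lambda^{l-L}$.

*Moves.* Suppose that the moves before a free frame have been translated into a pseudo-orbit. A piece of $\mathcal O_\pm$ can be centered at any return near the time $n$. Then $a_\pm(t)$ is close to $u\,a_\pm^0(t-t_0)$ around that time, with $|u|=1$.

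Waiting one more return increases $t_0$ by $\pi/(2\Omega)$ and multiplies $u$ by $-i$, up to errors that are small with $\kappa_0$, $1/P$ and $r$. The move $(n,\pm,k)$ selects the $k$-th of the four consecutive possibilities closest to $n$. Thus $|t_0-n|\le C/\Omega$, with $C$ numerical. We define $u$ using the sequence that rests afterwards. Later moves change $t_0$ and the phase by $O(e^{-cP})$.

*Proof of (i).* On any time interval of length $P/5$, the core is within $Ce^{-cP}+o(1)$ of a translate of $\mathcal O$ or $\mathcal O_\pm$. Here $o(1)\to0$ as $r\to0$. Convolution with $g_1$ annihilates $\mathcal O$. By (3.2), $g_1*a$ is therefore the sum of the filtered homoclinic orbits, with a pointwise error $Ce^{-c\sqrt P}+o(1)$.

As $\kappa_0\to0$, a filtered homoclinic orbit, restricted to the integers, converges in $\ell^1$ to $u\check\chi(\cdot-t_0)$ on its own side and to $0$ on the other. Moreover $\|\check\chi(\cdot-t_0)-\delta_n\|_{\ell^1(\mathbb Z)}\le C/\Omega$. The nonlinear terms in (3.3) contribute $O(\kappa_\pm P)$ per frame. Choosing the constants in the stated order proves (i).

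*Proof of (ii).* The first assertion was proved above. The nonlinear parts of $f_x$ and $f_x'$ differ by at most
$$\kappa^{-1}\min(2\kappa^2\varepsilon^{3x/2},C\|q-q'\|_2)\le C\varepsilon^{1.35x}\|q-q'\|_2^{0.1}.$$
Now use (3.2). ∎

## 4 Choice of the homoclinic chain

### 4.1 A cascade of filters

On each side, let real frequencies $E_j(n)$ be given for $j\ge1$ and $n\ge0$. Put $\Theta_j(n)=\sum_{0\le l<n}E_j(l)$ and $L_j=3^{15j}L_0$, and define
$$
(A_je)_n=\frac1{L_j}\sum_{l=L_j}^{2L_j-1}e^{-i(\Theta_j(n)-\Theta_j(n-l))}e_{n-l},\qquad N_j=1-A_j .
$$
The operator $N_j$ has norm at most $2$ on $\ell^1$. If $E_j$ is constant, $N_j$ is a convolution whose symbol vanishes at $E_j$.

A *correction* is a signal $\beta=\beta(\mathbf s)$ with $|\beta_n|\le1/(800P)$, whose values in each frame depend only on the moves in earlier frames. Given a correction, define recursively in $n$
$$
e^0=y-\beta,\qquad e^j=e^{j-1}+[A_je^j]_{\theta_j},\qquad \theta_j=\frac{3^{-j}}{200P}. \tag{4.1}
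$$
Let $e=\lim_je^j$. By Proposition 6(i), for every $\mathbf s$ and $m$,
$$
|e-u|_m\le\tfrac1{100},\qquad |e|_m\le2,\qquad |e^j|_m\le2. \tag{4.2}
$$

**Lemma 7.** *Suppose $\mathbf s$ and $\mathbf s'$ agree before frame $m$. Then for $j\le\infty$ and $\tau\ge0$,*
$$\sum_{n\le mP-\tau}|e_n^j(\mathbf s)-e_n^j(\mathbf s')|\le Ce^{-c\sqrt\tau}.$$
*The constants do not depend on $L_0$, on the frequencies or on $\beta$.*

**Proof.** The two corrections agree up to the time $mP$. The difference at step $j$ is bounded by the difference at step $j-1$, convolved with the renewal measure of the uniform law on $[L_j,2L_j)$. This measure gives mass at most $1+\tau/L_j$ to $[0,\tau]$. So the whole cascade amplifies a perturbation, during a time $\tau$, by at most
$$\prod_j(1+\tau/L_j)\le\exp(C\log^2(2+\tau)).$$
Combine this with Proposition 6(ii). ∎

### 4.2 The balancing theorem

**Theorem 8.** *There is an $L_0$, independent of $\kappa_\pm$ and $X$, with the following property. For any frequencies and any correction, there is a sequence $\mathbf s$ for which no truncation in (4.1) is active. That is,*
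$$
y-\beta=e^0,\qquad e^{j-1}=N_je^j\quad\text{for all }j\ge1 .
$$

**Proof.** Put $\mu_0=1/32$ and $T_0=1$. For $i\ge1$ put
$$
\mu_i=3^{-2^i}/2400,\qquad k_i=\lceil C_*2^i\mu_i^{-3}\rceil,\qquad T_i=k_iT_{i-1},
$$
where $C_*$ is a large constant. Divide the frames into consecutive *blocks of level $i$*, each made of $T_i$ frames. We look for $\mathbf s$ such that, on both sides,
$$
\Big|\sum_{n\in I}e^{i\Theta_j(n)}e_n\Big|\le3\mu_iT_i\qquad\text{for every block $I$ of level $i\ge1$ and every }j\le2^i. \tag{4.3}
$$

*Why (4.3) suffices.* Take the least $i\ge1$ with $j\le2^i$. Then $T_i\le C3^{7\cdot2^i}\le C3^{14j}$. The window in $A_j$ consists of full blocks of level $i$ and at most two partial ones. Hence
$$|A_je|\le3\mu_i/P+4T_i/L_j\le\theta_j/2$$
if $L_0$ is large. Since $|e^j-e|\le\sum_{j'>j}\theta_{j'}=\theta_j/2$, we get $|A_je^j|\le\theta_j$.

*The inductive claim.* For a signal $\ell$, called a *test*, put $V_m(\ell)=\|\ell\|_m/8$ if frame $m$ is free, and $V_m(\ell)=-\|\ell\|_m/16$ if it is blocked. For a block $I$, let $m_-$ be its first frame and $m_+$ the first frame after it. Put
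$$G(\ell)=\sum_{m_-\le m\le m_+}\|\ell\|_m,\qquad \langle\ell,e\rangle_I=\operatorname{Re}\sum_{n\in I,\pm}\bar\ell_ne_n.$$

We claim the following. Given a block $I$ of level $i$, the earlier moves and a test $\ell$, there are moves in $I$ such that, *for all later moves*, (4.3) holds for all blocks contained in $I$, and
$$
\langle\ell,e\rangle_I+V_{m_+}(\ell)-V_{m_-}(\ell)\ge\mu_iG(\ell). \tag{4.4}
$$

*Level $0$.* Put $g=\|\ell\|_{m_-}$ and $g'=\|\ell\|_{m_+}$, and use (4.2). If the frame is blocked, the left side of (4.4) is at least $(\frac1{16}-\frac1{100})g+\frac18g'$.

If it is free, Proposition 6(i) provides a pulse with $\langle\ell,u\rangle_I\ge g/2$. This pulse and the rest give, respectively, at least
$$
\left(\tfrac12-\tfrac1{100}-\tfrac18\right)g-\tfrac1{16}g',\qquad -\left(\tfrac1{100}+\tfrac18\right)g+\tfrac18g' .
$$
The mean of these two numbers is at least $(g+g')/32$, so one of the two moves works.

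*Level $i\ge1$.* We may assume $G=G(\ell)>0$. Let $I_0,\dots,I_{k-1}$, with $k=k_i$, be the blocks of level $i-1$ in $I$. Let $w$ have one nonzero entry in each frame $m$ of $I$, of modulus $2\mu_i$, chosen so that its pairing with $\ell$ is $2\mu_i\|\ell\|_m$. Define the vectors
$$
S_l=\Big(\sum_{n\in I_0\cup\dots\cup I_{l-1}}e^{i\Theta_j(n)}(e-w)_n\Big)_{j\le2^i,\ \pm}.
$$
They depend on all the moves, including future ones. Let $\tilde S_0=0$, and let $\tilde S_l$ be the value of $S_{l-1}$ for the sequence that rests from $I_{l-1}$ on.

By (4.2) and Lemma 7, both $|S_{l+1}-S_l|$ and $|\tilde S_l-S_l|$ are at most $C2^{i/2}T_{i-1}$. Expanding $|S_{l+1}|^2$ gives
$$
2\sum_{l<k}\operatorname{Re}\langle\tilde S_l,S_{l+1}-S_l\rangle\ge|S_k|^2-D,\qquad D=C2^ikT_{i-1}^2 .
$$
Put $\Lambda=D/(\mu_iG)$. Define a new test by
$$\ell'_n=\Lambda\ell_n-2\sum_j\tilde S_{l,j}e^{-i\Theta_j(n)}\ \text{ on }I_l,\qquad \ell'=\Lambda\ell\ \text{ on frame }m_+.$$
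Its values on $I_l$ and on the next frame are known before $I_l$ begins. So we can apply the claim of level $i-1$ to $\ell'$ on $I_0,I_1,\dots$ in turn.

Add the resulting inequalities. The terms $V$ telescope, and $2\mu_i\le\mu_{i-1}$ allows us to replace $e$ by $e-w$. We get
$$
\Lambda\Big(\langle\ell,e-w\rangle_I+V_{m_+}(\ell)-V_{m_-}(\ell)\Big)\ge|S_k|^2-D+\Lambda\mu_{i-1}\|\ell\|_{m_+}.
$$
Dropping $|S_k|^2$, dividing by $\Lambda$ and adding $\langle\ell,w\rangle_I$ gives (4.4). On the other hand, the bracket is at most $4G$. Hence
$$|S_k|^2\le D(1+4/\mu_i)\le(\mu_iT_i)^2$$
if $C_*$ is large. As $w$ has $\ell^1$ norm $2\mu_iT_i$, this gives (4.3) for $I$. The claim is proved.

Finally, apply the claim to the first block of each level and take a limit point of the resulting sequences. There are finitely many moves in each frame, and $e_n$ is continuous in $\mathbf s$ by Lemma 7. So the limit satisfies (4.3) for all blocks. ∎

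## 5 Dynamics close to a distant standing wave

Let $R$ be a large target and $X=R/64$. We work on the box $[1,R]$ of one half-line, with the norm
$$|w|_*=\max_{1\le x\le R}\varepsilon^{-x}|w_x|.$$

The symbol $\mathcal L$ stands for $\varepsilon^{-C\eta R}$, where $C$ is a numerical constant that may change from line to line. It changes a bounded number of times, and we fix $\eta$ so that always $\mathcal L\le\varepsilon^{-R/1000}$. For small $\varepsilon$ and large $R$, the factor $\mathcal L$ absorbs $(\rho/\varepsilon)^R$, the $R$-th powers of numerical constants, and all constants independent of $R$, including $1/\kappa$.

### 5.1 The standing waves

**Lemma 9.** *Let $\sigma_*=c\sqrt{d_R}$, with $c$ small. For $0\le\sigma\le\sigma_*$ there are a real vector $\varphi_\sigma$ and a number $\omega_\sigma$ such that*
$$
H_R\varphi_\sigma+1_{x>X}\varphi_\sigma^3=\omega_\sigma\varphi_\sigma,\qquad \sigma\le\|\varphi_\sigma\|_2\le2\sigma,\qquad |\omega_\sigma-\lambda_1|\le C\sigma^2,
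$$
$$
|\omega_\sigma-\omega_{\sigma'}|\le C|\sigma-\sigma'|,\qquad |(\varphi_\sigma-\varphi_{\sigma'})_x|\le\mathcal L|\sigma-\sigma'|\varepsilon^{|x-x_*|}.
$$

**Proof.** Let $G_\omega$ be $(\omega-H_R)^{-1}$ on $\psi^\perp$ and zero on $\psi$, and let $\mathcal N(\varphi)=1_{x>X}\varphi^3$. We solve
$$
\varphi=\sigma\psi+G_\omega\mathcal N(\varphi),\qquad \omega=\lambda_1+\sigma^{-1}\langle\psi,\mathcal N(\varphi)\rangle .
$$
For $|\omega-\lambda_1|\le d_R/2$ we have $\|G_\omega\|\le2/d_R$. In the variables $\varphi/\sigma$ and $\omega/d_R$ the right sides define a contraction near $(\psi,\lambda_1/d_R)$, with constant $C\sigma^2/d_R$. The solution $(\varphi_\sigma,\omega_\sigma)$ is Lipschitz in $\sigma$, with values in $\ell^2\times\mathbb R$ and a numerical constant.

For the decay, (2.1) gives $|G_\omega(x,y)|\le R^3\rho^{|x-y|}$. Fix $\omega=\omega_\sigma$ and iterate the first equation from $0$. The $k$-th iterate is within $2^{-k}$ of $\varphi_\sigma$, and it is bounded by $R^{5k}\rho^{|x-x_*|}$. Taking $k=10\log_2R$ gives $|\varphi_{\sigma,x}|\le2R^{-10}$ for $|x-x_*|\ge\sqrt R$.

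Therefore $m=\max_x\rho^{-|x-x_*|}|\varphi_{\sigma,x}|$ satisfies $m\le R^3+R^4(\rho^{-\sqrt R}+4R^{-20}m)$, and so $m\le\mathcal L$. Finally, subtract the equations for $\sigma$ and $\sigma'$. The last assertion follows from this decay and the bounds
$$|\mathcal N(\varphi_\sigma)-\mathcal N(\varphi_{\sigma'})|\le C|\sigma-\sigma'|(|\varphi_\sigma|+|\varphi_{\sigma'}|),\qquad |(G_\omega-G_{\omega'})(x,y)|\le C|\omega-\omega'|d_R^{-2}Q_R(x,y).\qquad∎$$

### 5.2 The variational equation

Let $\varphi(t)=e^{-i\omega_\sigma t+i\theta}\varphi_\sigma$, and put $W(t)z=1_{x>X}(2|\varphi|^2z+\varphi^2\bar z)$. Let $U(t,s)$ be the real-linear propagator of $i\dot z=(H_R+W)z$.

In the frame rotating with $\varphi$, write $z=z'+iz''$. The equation becomes $\dot z'=-L_-z''$, $\dot z''=L_+z'$, where
$$L_-=\omega_\sigma-H_R-1_{x>X}\varphi_\sigma^2,\qquad L_+=L_--2\cdot1_{x>X}\varphi_\sigma^2 .$$
Call its generator $\mathbb A$.

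For $\sigma=0$ we have $\omega_0=\lambda_1$ and $U(t,s)=e^{-i(t-s)H_R}$. In that case the results of this section hold for any large dyadic $R$.

**Lemma 10.** *The eigenvalues of $\mathbb A$ are $\pm i\nu_k$, with $0\le\nu_1\le\dots\le\nu_R$. They satisfy $|\omega_\sigma\pm\nu_k|<2$ and $|\nu_k(\sigma)-\nu_k(\sigma')|\le\mathcal L|\sigma-\sigma'|^{1/4}$. Moreover,*
$$
|((U(t,s)-e^{-i(t-s)H_R})w)_x|\le\mathcal L\langle t-s\rangle^4\varepsilon^{\max(x,x_*)}|w|_*,\qquad |U(t,s)w|_*\le\mathcal L\langle t-s\rangle^4|w|_* . \tag{5.1}
$$
*If the waves with parameters $\sigma$ and $\sigma'$ have the same phase at time $t$, their propagators satisfy*
$$
|(U-U')(t,s)w|_*\le\mathcal L|\sigma-\sigma'|\langle t-s\rangle^{10}|w|_* . \tag{5.2}
$$

**Proof.** Let $\sigma>0$. The operators $L_\pm$ are within $d_R/10$ of $\lambda_1-H_R$, and $L_-\varphi_\sigma=0$. Hence $L_-\ge0$, and both quadratic forms are at least $d_R/4$ on $\varphi_\sigma^\perp$. So the $\nu_k^2$ are the eigenvalues of the nonnegative matrix $L_-^{1/2}L_+L_-^{1/2}$. The assertions on $\nu_k$ follow from $\|L_\pm\|\le1.1$, Weyl's inequality and the Hölder continuity of the square root.

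The component of $z'$ along $\varphi_\sigma$ is constant. The projection of $z$ on $\varphi_\sigma^\perp$ solves a system with a positive definite energy and a constant forcing, so it grows at most linearly. The remaining component grows at most quadratically. Thus $\|U(t,s)\|\le R\langle t-s\rangle^2$ on $\ell^2$.

Let $U_0=e^{-itH_R}$. Applying Duhamel's formula twice writes $U-U_0$ as an integral of $U_0WU_0$ plus a double integral of $U_0WUWU_0$, up to factors $-i$. By (2.1) and Lemma 9,
$$
|U_0w|_*\le\mathcal L|w|_*,\qquad \|WU_0w\|_2\le\mathcal L\varepsilon^{x_*}|w|_*,\qquad |(U_0Ww)_x|\le\mathcal L\varepsilon^{|x-x_*|}\|w\|_2 .
$$
Since $x_*+|x-x_*|\ge\max(x,x_*)$, this proves (5.1). One more application of Duhamel's formula gives (5.2). ∎

### 5.3 The response to a signal

For a rapidly decreasing sequence $\alpha$, define its *response*
$$
\mathcal R_t\alpha=\kappa\int_{\mathbb R}U(t,s)\Big(-i\sum_n\alpha_n\gamma(s-n)\,\delta_1\Big)ds .
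$$
It solves the variational equation as a function of $t$. By (5.1), $|\mathcal R_t\alpha|_*\le\mathcal L\sum_n\langle n-t\rangle^4|\alpha_n|$.

**Lemma 11.**

*(a) If $\hat\alpha$ vanishes at the $2R$ numbers $\omega_\sigma\pm\nu_k$, counted with multiplicity, then $\mathcal R_t\alpha=0$.*

*(b) For $x\le X$ and $\zeta\in\mathbb C$, we have $\mathcal R_t(\zeta g_x(\cdot-t))=-i\kappa\zeta\delta_x$.*

*(c) For any $w$ and $t$ there is an $\alpha$ with $\mathcal R_t\alpha=w$ and $|\alpha_n|\le\mathcal L|w|_*e^{-c\sqrt{|n-t|}}$.*

**Proof.** Pass to the rotating frame and expand $e^{-s\mathbb A}$ in exponentials times powers of $s$. This shows that $\int U(t,s)(f(s)\delta_1)\,ds$ depends only on the jets of $\hat f$ at the points $\omega_\sigma\pm\nu_k$, to the orders given by their multiplicities. That proves (a). It also shows that $f$ may be replaced by any source whose transform agrees with $\hat f$ near $[-2,2]$.

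(b) By Poisson summation, the source $\sum_ng_x(n-t)\gamma(s-n)$ has transform $e^{iEt}p_x(E)$ near $[-2,2]$. So it can be replaced by $p_x(i\partial_s)\delta(s-t)$. If $w$ is supported in $[1,X]$, where $W$ vanishes, integration by parts replaces a source $(i\partial_sf)w$ by $fH_Rw$. Since $p_x(H_R)\delta_1=\delta_x$, (b) follows.

(c) The matrix $H_R$ is tridiagonal and $W$ acts site by site. Hence
$$\zeta\delta_{x+1}=J_x^{-1}\big(\mathbb A(i\zeta\delta_x)+\zeta'\delta_x-J_{x-1}\zeta\delta_{x-1}\big),\qquad |\zeta'|\le3|\zeta|.$$
By induction and (2.1), in the rotating frame $w=\sum_{k<R}\mathbb A^k(\zeta_k\delta_1)$, with $\sum|\zeta_k|\le\mathcal L|w|_*$. The vector $\mathbb A^k(\zeta_k\delta_1)$ is produced by the source $\zeta_k\delta^{(k)}(s-t)\delta_1$ in that frame.

So $w$ is produced by a source at site $1$ whose transform is $e^{iEt}$ times a polynomial bounded by $\mathcal L|w|_*$ for $|E|\le10$. Multiply this transform by $i\chi/(\kappa\hat a^0)$, invert it, and restrict to the integers. As in (b) and (3.2), this gives $\alpha$. ∎

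## 6 Proof of the main theorem

### 6.1 The environment and the schedule

Fix the constants of Proposition 6. Choose $K$ so that, with positive probability, both half-lines satisfy (2.1) and the right one has infinitely many targets. This determines $L_0$ and the constants $C_0,C_1,C_2$ below, none of which depends on $\kappa_\pm$. We then require $\kappa_\pm$ to be small in terms of all of them.

The core, the two links and the two half-lines are independent. By **H3**, the resulting event has positive probability. By ergodicity, almost surely it occurs at some position in $\mathbb Z$. We fix such a position.

Divide time into *epochs* $[\tau_k,\tau_{k+1})$, with $\tau_1=0$. To epoch $k$ we assign a target $R=R_k\ge\tau_k^2$, with $R_k$ increasing and $R_1$ large. During this epoch $X(t)=R/64$.

The epoch consists of $3M$ *stages* of length $T=2^R$, where $M=\lceil\varepsilon^{-R/8}\rceil$. Its length is therefore at most $\mathcal L\varepsilon^{-R/8}$. The parameter $\sigma$ is constant in each stage.

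- In the first $M$ stages, $\sigma=0$.
- In the next $M$ stages, $\sigma$ increases in equal steps to $\sigma_*$.
- In the last $M$ stages, $\sigma$ decreases in equal steps to $0$.

On the left half-line, $\sigma=0$ throughout. Let $\varphi(t)$ be the corresponding standing wave, with continuous phase. In each stage, $W$, $U$ and $\mathcal R$ refer to the wave of that stage, extended to all times.

For each dyadic $n$, let the frequencies $E_j$ with $2n-2<j\le4n-2$ be the $2n$ numbers $\omega_\sigma\pm\nu_l$ of the box $[1,n]$. We use the current value of $\sigma$ if $n=R_k$ and we are in epoch $k$. Otherwise we use $\sigma=0$, and then the list contains the eigenvalues of $H_n$.

### 6.2 Decomposition of the solution

Fix an epoch and a side, and put $j_R=4R-2$. For any $\mathbf s$, define sequences depending on $t$ by
$$
\alpha(t)=\alpha^0(t)+\sum_{j\le j_R}N_1\cdots N_{j-1}\pi_j(t),\qquad \pi_j(t)=1_{n>t}\,A_j(1_{n\le t}\,e^j),
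$$
$$
\alpha^0_n(t)=\sum_x\int(1_{s\le t}-1_{n\le t})\,g_x(n-s)f_x(s)\,ds .
$$
Put $z(t)=\mathcal R_t\alpha(t)$. This will be the part of the solution created by the recent pulses.

**Lemma 12.** *For every $\mathbf s$ we have $|z|_*\le\mathcal L$ and $|z_x|\le C_0\kappa\,\varepsilon^{0.9x}$, where $C_0\ge1$ does not depend on $\kappa$ or $R$.*

**Proof.** By (3.2), $|\alpha_n^0|\le Ce^{-c\sqrt{|n-t|}}$. By (4.2), the $j$-th term of the sum is supported in $(t,t+4L_j]$ and has $\ell^1$ norm at most $C2^jL_j$. So $\sum_n\langle n-t\rangle^{10}|\alpha_n(t)|\le\mathcal L$, and the first bound follows.

For $j\ge3$, let $n$ be the largest dyadic number with $4n-2<j$. Then $j/8\le n\le R/2$. The filters $N_1,\dots,N_{4n-2}$ have constant frequencies after the time $\tau_k$. Hence the transform of the $j$-th term vanishes at the eigenvalues of $H_n$. Its response would be zero if $U$ were replaced by the propagator of $H_n$.

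By Lemma 4 and (5.1), its response at $x$ is therefore at most
$$
C\kappa\,3^{76j}\left(\varepsilon^{(1-2\eta)\max(x,j/8)}+\mathcal L\varepsilon^{\max(x,x_*)}\right).
$$
The terms $j=1,2$ and $\alpha^0$ are bounded by $C\kappa(\varepsilon^{(1-2\eta)x}+\mathcal L\varepsilon^{\max(x,x_*)})$. Sum over $j$, using $\varepsilon^{\eta/8}\le3^{-77}$ and $x_*\ge R/32$. ∎

Next we account for what is left over from earlier epochs and for what leaves the box. Put
$$h^0(t)=e^{-i(t-\tau_k)H_\infty}(q-z)(\tau_k).$$
Let $\vartheta(t)$ decrease linearly from $1$ to $0$ during the first $M$ stages and vanish afterwards. Thus $\vartheta\varphi=0$. Define $h=q$ for $x>R$. On the box, define $h$ and $w$ by
$$
i\dot h=H_Rh+J_Rq_{R+1}\delta_R+i\dot\vartheta h^0,\qquad h(\tau_k)=h^0(\tau_k),\qquad w=q-\varphi-z-h .
$$
Then $w(\tau_k)=0$. The function $h^1=h-\vartheta h^0$ vanishes at $\tau_k$ and satisfies
$$
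i\dot h^1=H_\infty h^1+J_R(\varphi+z+w)_R\,\delta_{R+1}+1_{x>R}\big(|q|^2q-i\dot\vartheta h^0\big). \tag{6.1}
$$

### 6.3 The correction and the error equation

Consider a stage $[t_0,t_0+T)$, and put $t_1=t_0+3T/4$. Let $\mathbf s^*$ agree with $\mathbf s$ in the frames that end before $t_0+T/2$, and rest afterwards. Let $w^*$ be the value of $w(t_0)$ for $\mathbf s^*$.

Take the sequence $\alpha^*$ given by Lemma 11(c) with $\mathcal R_{t_1}\alpha^*=-U(t_1,t_0)w^*$. Set
$$\beta_n=[\alpha^*_n]_{1/(800P)}\quad\text{for }|n-t_1|\le T/8,$$
and $\beta_n=0$ in the rest of the stage. Since $w(t_0)$ involves $\beta_n$ only for $n\le t_0$, this defines a correction recursively.

The vector $w(t_0)$ is an affine function of $q$ on $[\tau_k,t_0]$, of the $e_n^j$ with $n\le t_0$, and of the $f_x$ weighted by the kernels (3.2). Proposition 6(ii) and Lemma 7 therefore give
$$
|w^*-w(t_0)|_*\le\varepsilon^{-3R}e^{-c\sqrt T}\le\varepsilon^R . \tag{6.2}
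$$

**From now on $\mathbf s$ is the sequence given by Theorem 8.**

We have $N_j(1_{n\le t}e^j)=1_{n\le t}e^{j-1}-\pi_j$. Telescoping gives
$$
\alpha(t)=\alpha^0(t)+1_{n\le t}(y-\beta)-N_1\cdots N_{j_R}(1_{n\le t}e^{j_R}).
$$
Between integer times, $\dot\alpha=\sum_xf_x(t)g_x(\cdot-t)$. At an integer time $n$, the sequence $\alpha^0$ jumps by $-y_n\delta_n$. So $\alpha$ jumps by $-\beta_n\delta_n-N_1\cdots N_{j_R}(e_n^{j_R}\delta_n)$.

Suppose that $q$ solves (1.1) and that the truncation in (3.3) is inactive at time $t$. By Lemma 11(b),
$$i\dot z=(H_R+W)z+\kappa a\delta_1+1_{x\le X}|q|^2q.$$
Subtracting the equations for $\varphi$, $z$ and $h$ from the equation for $q$ gives
$$
i\dot w=(H_R+W)w+\mathcal E,\qquad \mathcal E=1_{x>X}\big(|q|^2q-|\varphi|^2\varphi\big)-W(z+w)-i\dot\vartheta h^0 . \tag{6.3}
$$

At an integer time $n$, $w$ jumps by $\mathcal R_n(\beta_n\delta_n)$ plus the following errors.

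- The term $\mathcal R_nN_1\cdots N_{j_R}(e_n^{j_R}\delta_n)$. With the frequencies frozen at their current values it vanishes, by Lemma 11(a). The sequence is supported in an interval of length $\mathcal L$, on which the frequencies vary by at most $\mathcal LM^{-1/4}$, by Lemmas 9 and 10. So this term has $|\cdot|_*$ norm at most $\mathcal L\varepsilon^{R/32}$.
- At a change of stage, the jump of $\varphi$. By Lemma 9 its norm is at most $\mathcal LM^{-1}\varepsilon^{-x_*}\le\mathcal L\varepsilon^{R/16}$.
- At a change of stage, the jump of $z$ caused by the change of $U$. By (5.2) its norm is at most $\mathcal LM^{-1}$.

### 6.4 Enclosures during an epoch

**Lemma 13.** *Suppose that $q$ solves (1.1) up to the time $\tau_k$ and that, on both sides,*
$$
|q_x(\tau_k)|\le2C_0\kappa\,\varepsilon^{0.6x}. \tag{6.4}
$$
*Then $q$ solves (1.1) during epoch $k$, and there*
$$
|w|_*\le\varepsilon^{R/200},\qquad |h^1_x|\le\varepsilon^{3R/4+3|x-R|/4}. \tag{6.5}
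$$
*Moreover, (6.4) holds at $\tau_{k+1}$.*

**Proof.** Gronwall's inequality in $\ell^2$ with the weight $\varepsilon^{-x}$ gives $|q_x(\tau_k)|\le Ce^{2\tau_k}\varepsilon^x\le\mathcal L\varepsilon^x$, because $R\ge\tau_k^2$. Combine this with (6.4), Lemma 12 and the bound for $Q_\infty$. For all $t$ and $x$ we get
$$
|h^0_x(t)|\le\min\big(C_1\kappa\,\varepsilon^{x/2},\ \mathcal L\rho^x\big).
$$
We use a continuation argument on both sides at once. Assume (6.5) up to some time. We show that the equations above are valid up to that time and that (6.5) improves.

*The cutoffs are inactive.* We have $q=\varphi+z+w+\vartheta h^0+h^1$. For $x\le X$, Lemma 9 gives $|\varphi_x|\le\mathcal L\varepsilon^{R/128}\varepsilon^{x/2}$. Hence $|q_x|\le C_2\kappa\,\varepsilon^{x/2}$ for $x\le X$. Since $C_2^3\kappa<1$, the truncation in (3.3) is inactive. Also $\|q\|_2\le C\kappa+2\sigma_*<r/4$. So $q$ solves (1.1), and (6.3) holds.

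*The bound for $h^1$.* In (6.1) we have $|(\varphi+z+w)_R|\le\mathcal L\varepsilon^{15R/16}$ and $\int|\dot\vartheta|\,dt=1$. For $x>R$ we have $|q_x|\le2\varepsilon^{3x/4}$. The epoch lasts at most $\mathcal L\varepsilon^{-R/8}$. By (2.1),
$$|h^1_x|\le\mathcal L\varepsilon^{13R/16+0.8|x-R|},$$
which improves (6.5).

*The bound for $w$.* Since $\vartheta\varphi=0$,
$$
|\mathcal E_x|\le C\,1_{x>X}\big(|z+w+\vartheta h^0|^2+|h^1|^2+|\varphi|^2|h^1|\big)+M^{-1}|h^0_x| .
$$
After division by $\varepsilon^x$, the four terms are bounded respectively by
$$\mathcal L\varepsilon^{R/64},\qquad \varepsilon^{R/2},\qquad \mathcal L\varepsilon^{3R/2-2x_*},\qquad \mathcal L\varepsilon^{R/8}.$$
Thus $|\mathcal E|_*\le\mathcal L\varepsilon^{R/64}$. A stage has length $T\le\mathcal L$. By (5.1) and the bounds for the jumps, for $t_0\le t\le t_0+T$,
$$
\big|w(t)-U(t,t_0)w(t_0)-\mathcal R_t(1_{t_0<n\le t}\,\beta)\big|_*\le\mathcal L_1\varepsilon^{R/64}, \tag{6.6}
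$$
where $\mathcal L_1$ is one fixed quantity of type $\mathcal L$.

Assume that $|w(t_0)|_*\le2\mathcal L_1\varepsilon^{R/64}$, which is true in the first stage. By (6.2) and Lemma 11(c), $|\alpha_n^*|\le\mathcal L\varepsilon^{R/64}$, so $\beta$ is not truncated. Then (6.6) gives $|w|_*\le\mathcal L\varepsilon^{R/64}$ during the stage, which improves (6.5).

At $t=t_0+T$, the two terms subtracted in (6.6) cancel up to $\mathcal L(\varepsilon^R+e^{-c\sqrt T})$. This follows from (6.2) and the decay of $\alpha^*$. Hence $|w(t_0+T)|_*\le2\mathcal L_1\varepsilon^{R/64}$, and the argument passes to the next stage.

*The end of the epoch.* In the last stage $q=z+w+h^1$. By (6.5), $|w_x|+|h^1_x|\le\kappa\,\varepsilon^{0.6x}$. Together with Lemma 12, this gives (6.4) at $\tau_{k+1}$. ∎

### 6.5 Conclusion of the proof of Theorem 1

Since $q^\pm(0)=0$, (6.4) holds for $k=1$. By Lemma 13, $q$ solves (1.1) for all $t\ge0$, and its initial datum is supported on the core.

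Let $t_k$ belong to the stage of epoch $k$ in which $\sigma=\sigma_*$. On the right half-line, Lemma 9 shows that the mass of $\varphi$ in $x\le X$ is exponentially small in $R_k$. By Lemmas 12 and 13, so is the mass of $q-\varphi$ in $x>X$. Hence
$$
\sum_{x>R_k/64}|q^+_x(t_k)|^2\ge\tfrac12\sigma_*^2=R_k^{-o(1)} .
$$
Finally, $MT\le t_k\le\sqrt{R_k}+3MT$, so $\log t_k$ is comparable to $R_k$. ∎

## Appendix. Proof of Lemma 5

For an interval $I$, write $\lambda_1(I)>\lambda_2(I)$ for the top two eigenvalues of the restriction of $H$ to $I$. Put $\Phi_n(m)=\mathbb P(\lambda_1([1,n])>m)$. This function is continuous, because $\lambda_1$ is strictly increasing in $v_1$.

Let $p=10^{-6}$, and let $m_n$ be the least solution of $\Phi_n(m_n)=p$. Then $m_n$ is nondecreasing and tends to $E_+=v_++2J_+$, where $v_+$ and $J_+$ are the maxima of the supports of $v_0$ and $J_0$.

*The convergence is slow.* This is the usual Lifshitz tail argument. For a normalized $\psi\ge0$ supported in $[1,n]$,
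$$
E_+-\langle\psi,H\psi\rangle\ge\sum_x(v_+-v_x)\psi_x^2+J_+\sum_x(\psi_{x+1}-\psi_x)^2 .
$$
Suppose that the left side is at most $g$, and that among any $l$ consecutive sites there is one with $v_x\le v_+-\sqrt g$. The discrete Poincaré inequality then gives $1\le C_l(\sqrt g+g/J_+)$, which is false for small $g$. Hence $\Phi_n(E_+-g)\le n(C\sqrt g)^l$ for each $l$ and small $g$.

It follows that $E_+-m_n\ge n^{-a}$ for each $a>0$ and all large $n$. The dyadic increments of $m_n$ sum to $E_+-m_n$. So there is an infinite sequence of dyadic $n$ along which $m_{2n}-m_n=n^{-o(1)}$.

*An event of fixed probability.* For such an $n$, put $R=256n$ and $m=m_n+C/n^2$. Cover $[1,R]$ by at most $600$ half-overlapping intervals of length $n$. Take a subordinate partition $\sum\chi_i^2=1$ with Lipschitz constants $O(1/n)$. The IMS localization formula gives $H_R\le\sum\chi_iH_R\chi_i+C/n^2$. Therefore $\Phi_R(m)\le600p$.

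Let $\tau$ be the first site with $\lambda_1([1,\tau])>m$. If $\lambda_2([1,R])>m$, then deleting the site $\tau$ and using interlacing gives $\lambda_1((\tau,R])>m$. Since $\tau$ is a stopping time, $\mathbb P(\lambda_2([1,R])>m)\le(600p)^2$.

Consider the event
$$
\lambda_1((11n,13n])>m_{2n},\qquad \lambda_1([1,10n])\le m,\qquad \lambda_1((14n,R])\le m,\qquad \lambda_2([1,R])\le m .
$$
The first three conditions are independent. So the event has probability at least $p(1-1200p)-(600p)^2\ge p/2$. By Fatou's lemma, it occurs for infinitely many of our $n$ with probability at least $p/2$.

On this event, for large $n$, we have $\lambda_1-\lambda_2\ge d_R:=(m_{2n}-m_n)/2$. Suppose that the largest entry of $\psi$ were outside $[8n,16n]$. By (2.1), the restriction of $\psi$ to $[1,10n]$ or to $(14n,R]$ would have a Rayleigh quotient exponentially close to $\lambda_1$. It would then exceed $m$, a contradiction. Hence $x_*\in[R/32,R/16]$. ∎
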